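\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title[The generalized Chern conjecture over $\BQ$]{The generalized Chern conjecture fails for rationally aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension $d\ge 84$ we construct closed manifolds with rationally acyclic universal cover, flat tangent bundle and nonzero Euler characteristic. Thus the generalized Chern conjecture becomes false as soon as the higher homotopy groups are allowed to be torsion. These manifolds satisfy no uniform Milnor--Wood inequality, and their Euler characteristic can have either sign. The proof produces fibres of the wrong Euler characteristic in a family of rational fibrations over the circle. The conjecture for aspherical manifolds is not settled here.
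\end{abstract}
\maketitle

\section{Introduction}

A vector bundle over a manifold $M$ is \emph{flat} if it is associated to a linear representation of $\pi_1(M)$. Milnor \cite{Mi} showed that the torus is the only closed oriented surface whose tangent bundle is flat. The expected extension to higher dimensions is known as the generalized Chern conjecture (see \cite{BG1,BG2}):

\begin{conj}\label{conj}
If a closed aspherical manifold has a flat tangent bundle, then its Euler characteristic is zero.
\end{conj}

Hirsch and Thurston \cite{HT} treated free products of virtually solvable groups, and Bucher and Gelander \cite{BG1} treated manifolds that are locally products of surfaces. Chern's own conjecture concerns flat connections without torsion. It is known for complete connections \cite{KS} and for those with a parallel volume form \cite{Kl}.

Some hypothesis is needed in Conjecture \ref{conj}: Smillie \cite{Sm} obtained flat manifolds with $\chi\neq0$ by taking connected sums with products of spheres. These spheres are visible in the real homology of the universal cover. It is therefore natural to ask whether the conjecture is a statement about real homology, as are the known approaches to it through bounded cohomology and differential forms. Following Avramidi \cite{Av}, call a connected space \emph{rationally aspherical} if its universal cover is $\BQ$-acyclic, or equivalently if all its higher homotopy groups are torsion. Our main result is:

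\begin{thm}\label{thm:flat}
For every even $d\ge84$ there are closed smooth rationally aspherical $d$-manifolds with flat tangent bundle and nonzero Euler characteristic. Both signs of the Euler characteristic occur.
\end{thm}

For such a manifold, $H^*(\pi_1(M);E)\to H^*(M;E)$ is an isomorphism for every $\BQ\pi_1(M)$-module $E$. Hence no argument that uses asphericity only through cohomology in characteristic zero can prove Conjecture \ref{conj}.

\subsection*{Milnor--Wood inequalities}
Let $\chi(\xi)$ be the Euler number of an oriented vector bundle $\xi$ of rank $\dim M$. A Milnor--Wood inequality is a bound
\[
|\chi(\xi)|\le c\,|\chi(M)|\qquad\text{for all flat }\xi .
\]
If $c<1$, it implies Conjecture \ref{conj} for $M$. Milnor's constant is $1/2$, and the constant of \cite{BG1} for local products of $n$ hyperbolic planes is $2^{-n}$. In \cite{BG2} it is asked whether all closed aspherical manifolds of a given dimension satisfy such an inequality with a common finite constant.

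\subsection*{Statement of the main results}
For rationally aspherical manifolds the answer is negative. All our manifolds are smooth, and \emph{framed} means equipped with a trivialization of the stable tangent bundle. A group is \emph{normally poly-free} if it has a finite series of normal subgroups with free quotients, of any countable rank.

\begin{thm}\label{thm:MW}
Let $d=2m\ge84$. There are a nonzero integer $e\in 2^m\BZ$, of any prescribed sign, and closed framed rationally aspherical $d$-manifolds $M_g$, defined for all large $g$, such that:
\begin{enumerate}
\item $\chi(M_g)=e$, and $\pi_1(M_g)$ is normally poly-free;
\item every multiple of $2^m$ of absolute value at most $2^{m-1}(g-1)$ is the Euler number of a stably trivial flat bundle over $M_g$ with holonomy in $\mathrm{SL}(2,\BR)^m$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
For large $g$ there is a stably trivial flat bundle $\xi$ over $M_g$ with $\chi(\xi)=e=\chi(TM_g)$. The space $\mathrm{SO}/\mathrm{SO}(d)$ is $(d-1)$-connected, and its $d$-th homotopy group is infinite cyclic with a generator corresponding to $TS^d$. So both $\xi$ and $TM_g$ are pullbacks of $TS^d$ under maps of degree $e/2$. These maps are homotopic by Hopf's theorem, and $TM_g\cong\xi$.
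\end{proof}

The Hopf--Thurston conjecture predicts that $(-1)^m\chi\ge0$ for closed aspherical $2m$-manifolds. Its rational version fails as well:

\begin{cor}
For every $m\ge42$ there is a finitely presented, normally poly-free group $G$ that satisfies Poincar\'e duality of dimension $2m$ over $\BQ$ and has $(-1)^m\chi(G)<0$.
\end{cor}

Most of the paper is devoted to the following statement, which replaces Smillie's connected summands.

\begin{thm}\label{thm:fillings}
There are a closed connected $83$-manifold $F_0$, an integer $c_0$, and for each $q\ge1$ a compact framed rationally aspherical $84$-manifold $X_q$ with normally poly-free fundamental group, such that
\[
\partial X_q=F_0\qquad\text{and}\qquad\chi(X_q)=c_0-8q .
\]
\end{thm}

The closest earlier work is that of Avramidi \cite{Av}, who found closed rationally aspherical manifolds with $\ell^2$-homology outside the middle dimension. He closes up a manifold with boundary by Davis's reflection trick \cite{Da}. That step changes the Euler characteristic by an amount depending on a triangulation of the boundary, over which one has no control. The point of Theorem \ref{thm:fillings} is that the boundary does not depend on $q$.

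\begin{rem}
Our results fall short of a counterexample to Conjecture \ref{conj}. We repeatedly replace homology classes by multiples, and we do not claim that the resulting torsion can be removed. Nor do we claim that our manifolds are affine. The bound $84$ has not been optimized.
\end{rem}

\subsection*{Outline of the proof of Theorem \ref{thm:fillings}}
We start with a closed rationally aspherical $9$-manifold $N$ whose $\ell^2$-homology is nonzero. Let $Z$ be the product of $N\times N$ with $31$ surfaces. Then $\chi(Z)=0$, but $Z$ has $\ell^2$-homology in the middle degree, and its intersection form is hyperbolic. By a theorem of Kielak, the same is true with Novikov coefficients on a finite cover. We write this homology as
\[
\Theta\oplus\langle z,z'\rangle ,
\]
where $z,z'$ is a hyperbolic pair of degree $40$. Thus $\chi(\Theta)=-2$, which is the wrong sign.

Next we build a rationally aspherical cobordism from $Z$ to $Z$, with one extra boundary component $Y$. It identifies the two copies of $\Theta$, kills $z$ at one end and kills $z'$ at the other. Gluing the ends gives a manifold $W$ with boundary $Y$, and a new generator $t$ of the fundamental group.

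Consider the homomorphisms $\pi_1(W)\to\BZ$ that send $t$ to $q$ and are otherwise fixed. Homologically, each is a fibration whose fibre consists of $q$ copies of $\Theta$ and a part independent of $q$. They all agree on $Y$. After multiplying by two more surfaces, we realize these fibres by manifolds with a common boundary.

\subsection*{Structure of the paper}
Section \ref{sec:background} collects the results we quote. Section \ref{sec:groups} treats two constructions with right-angled groups. In Section \ref{sec:realize} we realize algebraic cobordisms by rationally aspherical manifolds. The manifolds $Z$ and $W$ are built in Sections \ref{sec:Z} and \ref{sec:W}, and the fibres in Section \ref{sec:fibres}. Section \ref{sec:proofs} contains the proofs of Theorems \ref{thm:fillings} and \ref{thm:MW}.

\section{Background}\label{sec:background}

\subsection{Chain complexes}
We work with complexes of $\BQ G$-modules up to quasi-isomorphism. A complex is \emph{perfect} if it is equivalent to a bounded complex of finitely generated projective modules. Its Euler characteristic $\chi_G(P)$ is that of $\BQ\otimes^L_{\BQ G}P$. We write $P^*$ for the dual, $P[k]$ for the upward shift, and $\fib(f)=\cone(f)[-1]$.

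Given $X\to BG$, let $C(X)$ be the rational chain complex of the induced cover. Complexes induced to a larger group keep their names. The one exception is $\BQ$, which is always the trivial module. If $G=\pi_1(X)$, then $X$ is rationally aspherical exactly when $C(X)\simeq\BQ$. A closed oriented $d$-manifold $X$ has an intersection form $C(X)\to C(X)^*[d]$.

We use the relative Hurewicz theorem modulo torsion for pairs of simply connected spaces. We also use the rational Hurewicz theorem \cite{KK}: if $X$ is simply connected and $\widetilde H_j(X;\BQ)=0$ for $j<k$, then $\pi_j(X)\otimes\BQ\cong H_j(X;\BQ)$ for $2\le j\le2k-2$.

\subsection{Poly-free groups and Novikov homology}
The class of normally poly-free groups is closed under subgroups, finite direct products and finite free products. It contains the orientable surface groups. Let $G$ be in this class.

\begin{enumerate}
\item[(A)] Finitely generated projective $\BQ G$-modules are stably free. This follows from the Farrell--Jones conjecture for $G$ \cite[Theorem A]{BKW}.
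\item[(B)] The Linnell ring $\cD_G\supset\BQ G$ is a division ring with involution, and $\cD_H\subset\cD_G$ for $H\le G$ \cite{JL}. If $H$ is normal and $G/H$ is free, then $\cD_H$ and $G$ generate a crossed product $\cD_H*(G/H)$. This is a free ideal ring, and by theorems of Lewin and Hughes $\cD_G$ is its universal field of fractions (see \cite[Section 2]{LL}).
\end{enumerate}

By $\ell^2$-homology we mean homology with coefficients in $\cD_G$. For $\phi\colon G\to\BZ$, the two Novikov rings are the completions of $\BQ G$ in the directions $\phi\to\pm\infty$. A perfect complex is \emph{$\phi$-acyclic} if it is acyclic over both. This property is preserved by duals and by induction compatible with $\phi$. A map is an \emph{$\ell^2$-equivalence}, or a \emph{$\phi$-equivalence}, if its cone is acyclic in the corresponding sense.

Call a finite index subgroup $H\le G$ \emph{accessible} if there is a chain $G=H_0\ge\dots\ge H_k=H$ with $H_{i+1}\supset\ker(H_i\to H_1(H_i;\BQ))$. Accessibility is transitive and passes to preimages. A finitely generated group is RFRS, in the sense of Agol \cite{Ag}, if its accessible subgroups intersect trivially. This property passes to finitely generated subgroups and to finite products. It holds for right-angled Artin groups and orientable surface groups \cite{KoS}.

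\begin{enumerate}
\item[(C)] If $G\ne1$ is finitely generated and RFRS, and $P$ is perfect and $\ell^2$-acyclic, then there are a finite index subgroup $G'$ and an epimorphism $\phi\colon G'\to\BZ$ such that $P$ is $\phi$-acyclic over $\BQ G'$ \cite[Theorem 5.2]{Ki}.
\item[(D)] If $\phi$ is onto, a $\phi$-acyclic perfect complex is perfect over $\BQ[\ker\phi]$. This is Ranicki's criterion, in the form of \cite[Theorem 1.3]{HS}.
\item[(E)] A subgroup of a product of three finitely presented groups is finitely presented if it surjects onto every pair of factors \cite[Theorem A]{BHMS}.
\end{enumerate}

\subsection{Surgery}
We recall Ranicki's algebraic theory \cite{Ra}, which simplifies because $2$ is invertible. A $d$-dimensional symmetric structure on a map $P\to P'$ of perfect complexes is a class in $H_d(G;\Sym^2P',\Sym^2P)$, with symmetric squares taken over $\BQ$. It makes the map a \emph{Poincar\'e pair} if the induced map $(P')^*[d]\to\cone(P\to P')$ is an equivalence. A compact oriented manifold gives a Poincar\'e pair through its diagonal. We use three standard facts.

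\begin{enumerate}
\item[(F)] (Thickening.) A symmetric form $s\colon P\to P^*[d]$ makes $\fib(s)\to P$ a $d$-dimensional Poincar\'e pair.
\item[(G)] (Surgery.) Let $Z$ be a closed oriented $d$-manifold. Suppose that the intersection form pulls back to a null-homotopic form under $i\colon J\to C(Z)$, with $J$ perfect. Then there is a $(d+1)$-dimensional Poincar\'e pair $C(Z)\oplus\cY\to\cone(i)$, where $\cY=\fib(\cone(i)\to J^*[d])$. Its boundary is the orthogonal sum of $C(Z)$ and $\cY$.
\item[(H)] A structure preserving map of Poincar\'e pairs is split surjective, and its kernel complexes satisfy Poincar\'e--Lefschetz duality.
\end{enumerate}

The following geometric fact is one source of torsion in our manifolds.

\begin{lem}\label{lem:embed}
Let $F$ be a compact connected framed $2n$-manifold with $n\ge3$, and let $F\to B$ induce an isomorphism on $\pi_1$. Suppose that the boundaries of $x_1,\dots,x_r\in\pi_{n+1}(B,F)\otimes\BQ$ span an isotropic submodule for the equivariant intersection form. Then one can do framed surgery over $B$ simultaneously on nonzero multiples of the $x_i$.
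\end{lem}

\begin{proof}
After clearing denominators, the $x_i$ determine framed immersions of spheres \cite[Theorem 1.1]{Wa} with $\lambda(x_i,x_j)=0$. Since $\lambda(x_i,x_i)$ is the symmetrization of the self-intersection $\mu(x_i)$, we have $2\mu(x_i)=0$. Hence $\mu(2x_i)=4\mu(x_i)=0$, and the classes $2x_i$ are represented by disjoint embeddings \cite[Chapter 5]{Wa}.
\end{proof}

\section{Two constructions with right-angled groups}\label{sec:groups}

\subsection{Killing the homology of a complex}
Let $L$ be a finite flag complex with a map to $BG$, and let $\widetilde L$ be the induced cover. Let $A_{\widetilde L}$ be the right-angled Artin group on the $1$-skeleton of $\widetilde L$, and put
\[
G\langle L\rangle=A_{\widetilde L}\rtimes G .
\]
This group arises from $G$ by adding one generator for each vertex of $L$ and one relation for each edge.

\begin{lem}\label{lem:wreath}
\begin{enumerate}
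\item If $G$ is normally poly-free, so is $G\langle L\rangle$.
\item If $G$ is finitely generated and RFRS, so is $G\langle L\rangle$.
\item Extend $\phi\colon G\to\BZ$ to $\Gamma=G\langle L\rangle$ by sending each vertex to $1$. Over $\BQ\Gamma$ there are a finite free complex $F$ in degrees $0,\dots,\dim L$ and a $\phi$-equivalence $F\to C(L)$ such that the composite $F\to C(L)\to\BQ[\Gamma/G]$ is the fibre of $\BQ[\Gamma/G]\to\BQ$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The lifts of one vertex of $L$ are pairwise nonadjacent. So $A_{\widetilde L}$ is a multiple HNN extension of the Artin group on the other vertices. The retraction killing these lifts is $G$-equivariant. Its kernel acts freely on the Bass--Serre tree, and is therefore free. Now repeat with the other vertices of $L$.

(2) Elements outside $A_{\widetilde L}$ are excluded by preimages of accessible subgroups of $G$. Let $1\ne w\in A_{\widetilde L}$. Choose a normal accessible subgroup $G'\le G$ such that the vertices occurring in $w$ remain distinct in $L'=\widetilde L/G'$ and acquire no new adjacencies. This only requires $G'$ to avoid finitely many nontrivial elements. The accessible subgroup $A_{\widetilde L}\rtimes G'$ maps to the RFRS group $A_{L'}$, and $w$ survives.

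(3) The Salvetti complex of $A_{\widetilde L}$ gives a resolution $\cdots\to F_1\to F_0\to\BQ[\Gamma/G]$ of $\BQ$. Here $F_j$ is free on the $j$-simplices of $L$, and
\[
\partial\sigma=\sum_{v\in\sigma}\pm(v-1)\,(\sigma\setminus v).
\]
As in Davis--Leary \cite{DL}, the formula $\sigma\mapsto\prod_{v\in\sigma}(v-1)\cdot\sigma$ defines a chain map $F\to C(L)$ over $\BQ[\Gamma/G]$. Each $v-1$ is a unit in both Novikov rings.
\end{proof}

\subsection{The reflection trick}
Let $X$ be a compact connected framed manifold, and let $T$ be a smooth flag triangulation of $\partial X\neq\emptyset$ with vertex set $S$. The dual cells make $X$ a manifold with corners \cite[Section 17]{Da}. Choose defining functions $f_s\ge0$ for the facets, and put
\[
R(X,T)=\{(x,y)\in X\times\BR^S:\ y_s^2=f_s(x)\text{ for all }s\in S\}.
\]
This is a closed connected manifold, made of $2^{|S|}$ copies of $X$ called chambers. It is framed, since it is a regular level set in a framed manifold. Inclusion--exclusion over the faces gives
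\begin{equation}\label{eq:davis}
\chi(R(X,T))=2^{|S|}\Big(\chi(X)+\sum_{\emptyset\ne\sigma\in T}(-1/2)^{|\sigma|}\Big).
\end{equation}

\begin{lem}\label{lem:davis}
If $X$ is rationally aspherical, so is $R(X,T)$. The fundamental group of $R(X,T)$ contains $G=\pi_1(X)$ and embeds in $G\langle T\rangle$.
\end{lem}

\begin{proof}
By \cite{Da}, the universal cover is an increasing union of copies of $\widetilde X$, each attached to the previous ones along a contractible set. This proves the first claim. The fundamental group is the kernel of $W_{\widetilde T}\rtimes G\to(\BZ/2)^S$, where $W_{\widetilde T}$ is the right-angled Coxeter group.

We now use a variant of the embedding of Davis and Januszkiewicz \cite{DJ}. Let the generator $\tau_s$ of $(\BZ/2)^S$ act on $A_{\widetilde T}$ by inverting the generators lying over $s$. Send the reflection at a vertex $v$ over $s$ to $v\tau_s$. This defines a $G$-equivariant homomorphism $W_{\widetilde T}\to A_{\widetilde T}\rtimes(\BZ/2)^S$. It takes reduced words to reduced words, so it is injective. It takes the above kernel into $G\langle T\rangle$.
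\end{proof}

\section{Realizing algebraic cobordisms}\label{sec:realize}

The purpose of this section is to prove the following relative of Avramidi's thickening theorem \cite{Av}. It needs more room than his, but it allows us to prescribe part of the boundary and the intersection form.

\begin{prop}\label{prop:realize}
Let $G$ be finitely presented and normally poly-free. Let $Z$ be a closed framed $2n$-manifold with a map to $BG$, where $n\ge3$ and $Z$ may be empty or disconnected. Let
\[
(\varepsilon,\eta)\colon C(Z)\oplus\cY\longrightarrow\BQ
\]
be a $(2n+1)$-dimensional Poincar\'e pair whose boundary is the orthogonal sum of $C(Z)$ and $\cY$, where $\varepsilon$ is the augmentation. Suppose that $\fib(\eta)$ has homology only in degrees $\ge c$, with $3c>2n$.

Then there is a compact framed rationally aspherical manifold $V$ with $\pi_1(V)=G$ and $\partial V=Z\sqcup Y$, inducing the given framing and map on $Z$. Moreover $Y$ is connected, $\pi_1(Y)\to\pi_1(V)$ is an isomorphism, and the augmentation of $C(Y)$ factors through $\eta$.
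\end{prop}

\begin{proof}
\emph{Step 1: a target for $Y$.} By the Dold--Kan correspondence, represent $\eta$ by a surjection of simplicial $\BQ G$-modules $\cY_\bullet\to\BQ$, with kernel $\cY^0_\bullet$. Let $\mathbb A$ be the preimage of $1$, a simplicial affine space with a $G$-action. Put $B=EG\times_G|\mathbb A|$. The formulas $x\mapsto x$ and $x\mapsto x^2$ define equivariant maps
\[
C(B)\to\cY\qquad\text{and}\qquad C(B)\to\Sym^2\cY .
\]
Forgetting the action, $\mathbb A\cong\cY^0_\bullet$ is a product of rational Eilenberg--MacLane spaces. Its rational homology is the free graded commutative algebra on $H_*(\cY^0)$. Up to nonzero scalars, our two maps are the projections onto the words of length at most $1$ and at most $2$. So they are onto in homology, and bijective below degrees $2c$ and $3c$ respectively.

\emph{Step 2: a first cobordism.} The fibre of $B\to BG$ has uniquely divisible reduced homology. Hence framed bordism satisfies $\Omega_*(BG,B)=H_*(BG,B;\BQ)$. By Step 1,
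\[
\Omega_j(BG,B)\cong H_j(G;\BQ,\Sym^2\cY)\qquad\text{for }j\le2n+1 .
\]
The diagonal maps the exact sequence
\[
\Omega_{2n+1}(BG,B)\to\Omega_{2n+1}(BG,Z\sqcup B)\to\Omega_{2n}(Z)\to\Omega_{2n}(BG,B)
\]
to the corresponding sequence for $\Sym^2C(Z)\oplus\Sym^2\cY\to\BQ$, bijectively on the outer terms. By a diagram chase, the given Poincar\'e structure is the image of a bordism class whose boundary in $\Omega_{2n}(Z)$ is the identity of $Z$.

We obtain a framed triad $(V;Z,Y)$ mapping to $(BG;Z,B)$. The induced map to $(\BQ;C(Z),\cY)$ preserves the Poincar\'e structures. By (H), its kernel complexes $K(V)$, $K(Y)$ and $K(V,Y)$ are perfect, and
\begin{equation}\label{eq:kernels}
K(V,Y)\simeq K(V)^*[2n+1].
\end{equation}
All the modifications below preserve the bordism class.

\emph{Step 3: below the middle dimension.} By framed surgery, make $Y$ and $V$ connected with fundamental group $G$. Since $2c>n+1$, we have $K_j(Y)=H_{j+1}(B,Y;\BQ G)$ for $j\le n$. The lowest nonzero homology module of a perfect complex is finitely generated, and here multiples of its generators are spherical. So surgery on $Y$, and then in the interior of $V$, gives
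\[
K_j(Y)=K_j(V)=0\qquad\text{for }j<n .
\]

\emph{Step 4: the middle dimension.} We argue as in Wall's $\pi$--$\pi$ theorem. The map $\pi_n(V)\otimes\BQ=K_n(V)\to K_n(V,Y)$ is onto. Represent multiples of generators by disjoint embedded spheres, tube them to $Y$, and remove neighbourhoods of the resulting $n$-discs. The boundaries of these discs are trivial in $Y$, and $BG$ is aspherical, so the new $Y$ still maps to $B$. Step 3 is preserved, and now $K_j(V,Y)=0$ for $j\le n$.

By \eqref{eq:kernels}, $K(V)$ is then a projective module $P$ in degree $n$. Removing a trivial disc adds a free summand to $P$, so by (A) we may take $P$ free. There is an exact sequence
\[
0\to P^*=K_{n+1}(V,Y)\to K_n(Y)\to P\to0 .
\]
The intersection form of $Y$ vanishes on $P^*$ and induces the evaluation pairing of $P^*$ with $P$. As $1/2\in\BQ$, we can correct lifts of a basis of $P$ by elements of $P^*$ so that they span an isotropic submodule. By Lemma \ref{lem:embed} we may attach $(n+1)$-handles to $V$ along multiples of these lifts, over $B$. This kills $P$, and $C(V)\simeq\BQ$.
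\end{proof}

\section{A manifold with hyperbolic Novikov homology}\label{sec:Z}

We first need a version of Avramidi's examples, with control on the dimension and on the fundamental group.

\begin{lem}\label{lem:N}
There is a closed framed rationally aspherical $9$-manifold $N$ with nonzero $\ell^2$-homology, whose fundamental group is normally poly-free and RFRS.
\end{lem}

\begin{proof}
Take the wedge of a product of five figure eights and a product of four figure eights. It is aspherical, and its fundamental group $A$ is a right-angled Artin group. Let $P\simeq\BQ$ be its cellular complex. Let $\alpha$ and $\beta$ be the cocycles dual to a top cell of the first and of the second summand.

A figure eight with generators $x,y$ has the $\ell^2$-cycle $(x-1)^{-1}e_x-(y-1)^{-1}e_y$. Taking products, we see that $\alpha$ and $\beta$ are nonzero on $\ell^2$-homology. Hence the symmetric form $s=\alpha\cdot\beta\colon P\to P^*[9]$ is nonzero on $\ell^2$-homology.

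Apply (F) and Proposition \ref{prop:realize}, with $Z=\emptyset$, $n=4$ and $c=3$. We get a framed rationally aspherical $9$-manifold $X$ with group $A$, such that $s$ factors through $C(X)\to C(X,\partial X)$. Put $N=R(X,T)$ for some $T$. Over $\pi_1(N)\ge A$, the map $C(X)\to C(X,\partial X)$ factors through $C(N)$. So $N$ has nonzero $\ell^2$-homology. The other claims follow from Lemmas \ref{lem:wreath} and \ref{lem:davis}.
\end{proof}

The next lemma lets us lift linear algebra over $\cD_G$ to the group ring. We write $\Perf(R)$ for the homotopy category of perfect complexes over $R$.

\begin{lem}\label{lem:local}
For $G$ normally poly-free, the Verdier quotient of $\Perf(\BQ G)$ by the $\ell^2$-acyclic complexes is equivalent to $\Perf(\cD_G)$.
\end{lem}

\begin{proof}
For a ring map $R\to R'$, let $\mathcal N$ be the kernel of $\Perf(R)\to\Perf(R')$. Call the map a \emph{localization} if $\Perf(R)/\mathcal N\to\Perf(R')$ is fully faithful. By Neeman's theorem \cite{Ne}, this means that $\fib(R\to R')$ lies in the localizing subcategory generated by $\mathcal N$. In that case $Q\oplus Q[1]$ lifts to $R$ for every perfect $R'$-complex $Q$. It follows that localizations compose.

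We show that $\BQ G\to\cD_G$ is a localization, by induction on the length of the series. Let $G/H$ be free, and suppose the claim holds for $H$. The map $\BQ G\to\cD_H*(G/H)$ is induced from $\BQ H\to\cD_H$, so it is a localization by Neeman's criterion. By (B), the map $\cD_H*(G/H)\to\cD_G$ universally inverts a set of matrices over a hereditary ring. Such a map is a localization by \cite{BD,NR}.

Essential surjectivity is clear, because $\cD_G$ is a division ring.
\end{proof}

By a \emph{hyperbolic module} we mean $H=H^+\oplus(H^+)^*[80]$, with its standard form and zero differential, where $H^+$ is a finitely generated graded free module.

\begin{prop}\label{prop:Z}
There are a closed framed rationally aspherical $80$-manifold $Z$ with normally poly-free fundamental group $\pi$, an epimorphism $\phi\colon\pi\to\BZ$, and $\phi$-equivalences
\[
C(Z)\xleftarrow{\ f\ }E\xrightarrow{\ h\ }H
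\]
with the following properties.
\begin{enumerate}
\item $H$ is a hyperbolic module in degrees $31,\dots,49$. It is nonzero in degree $40$, and $\chi_\pi(H)=0$.
\item The forms of $Z$ and of $H$ pull back to homotopic forms on $E$.
\item $E$ is a finite free complex in degrees $0,\dots,50$. In degrees $\le27$, the map $f$ identifies it with the cellular complex of $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Sigma$ be the surface of genus two, and start with $Z=N\times N\times\Sigma^{31}$. By the K\"unneth formula, its $\ell^2$-homology lies in degrees $31,\dots,49$. It is nonzero in degree $40$, by Lemma \ref{lem:N} and duality for $N$. The classes of degree $\le4$ in the first factor form a Lagrangian, so the intersection form over $\cD_\pi$ is hyperbolic. Also $\chi(Z)=0$. Hence $\cD_\pi\otimes C(Z)$ is isometric to $\cD_\pi\otimes H$ for some $H$ as in (1).

By Lemma \ref{lem:local}, this isometry is represented by $\ell^2$-equivalences $f,h$ out of a finite free complex $E$. The two forms on $E$ agree in the Verdier quotient. They therefore become homotopic after precomposition with a further $\ell^2$-equivalence. This gives (2).

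To obtain (3) we trim complexes, as in \cite{OS}. Given a based free complex $P$, let $P^{\langle k\rangle}$ be the subcomplex generated by all degrees $\le k$ and by a set of basis elements of degree $k+1$ whose boundaries form a $\cD_\pi$-basis of the boundaries. It has the $\ell^2$-homology of $P$ in degrees $\le k$, and none above.

Replace $E$ by $E^{\langle49\rangle}$. The subcomplexes $E^{\langle27\rangle}$ and $C(Z)^{\langle28\rangle}$ are $\ell^2$-acyclic. The map $f$ takes the first into the second, and $h$ kills the first. Form the pushout
\[
E'=E\oplus_{E^{\langle27\rangle}}C(Z)^{\langle28\rangle},
\]
and extend $f$ by the inclusion and $h$ by zero. These extensions are $\ell^2$-equivalences and satisfy (3). The cone of $E\to E'$ is equivalent to a free complex in degrees $\le29$. So the cone of $E\otimes E\to E'\otimes E'$ has dimension at most $79$, and restriction to $E$ is injective on homotopy classes of forms of degree $80$. Thus (2) holds for $E'$, which we rename $E$.

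Finally, $\pi$ is RFRS. Apply (C) to $\cone(f)\oplus\cone(h)$, and replace $Z$ by the corresponding finite cover. Properties (1)--(3) survive restriction to a finite index subgroup.
\end{proof}

\section{A family of algebraic fibrations}\label{sec:W}

Keep the notation of Proposition \ref{prop:Z}. Choose a hyperbolic pair $z,z'$ of degree $40$ among the basis elements, and write $H=\Theta\perp\langle z,z'\rangle$. Then $\chi_\pi(\Theta)=-2$.

\subsection{The cobordism}
Take two copies of all the data, indexed by $0$ and $1$, and let $G$ be the free product of the two copies of $\pi$. Give $H_0\oplus H_1$ the difference of the two forms. The submodule
\[
\Lambda=\{(x,-x):x\in\Theta\}\oplus\langle(z,0)\rangle\oplus\langle(0,z')\rangle
\]
is a Lagrangian, where the two copies of $\Theta$ are identified by their bases. Put
\[
\overline H=(H_0\oplus H_1)/\Lambda,\qquad P=\fib(E_0\oplus E_1\to\overline H),\qquad Z_{01}=Z_0\sqcup-Z_1 .
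\]
There is a $\phi$-equivalence $P\to\Lambda$. By Proposition \ref{prop:Z}(2), the form of $Z_{01}$ pulls back to a null-homotopic form on $P$.

Join $Z_0$ to $Z_1$ by an arc. The result $Z^+$ is rationally aspherical with group $G$. Let $P^+\to C(Z^+)$ be obtained from $P\to C(Z_{01})$ by adding this arc as a generator of degree one. It is an isomorphism in degrees $\le27$.

\begin{lem}\label{lem:L}
There is a finite flag complex $L$ of dimension at most $50$ with $\pi_1(L)=G$ and $C(L)\simeq P^+$, compatibly with the augmentations.
\end{lem}

\begin{proof}
Start with the $27$-skeleton of $Z^+$, and attach one cell for each remaining basis element of $P^+$, in order of degree. At every stage the universal cover has no reduced rational homology below degree $27$. The cycles along which we must attach have degree at most $49$. By the rational Hurewicz theorem they have spherical multiples, and passing to multiples only rescales the basis. Finally, replace the result by a homotopy equivalent simplicial complex of the same dimension, and subdivide barycentrically.
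\end{proof}

Let $\Gamma_0=G\langle L\rangle$. Extend $\phi$ from the two copies of $\pi$ to $\Gamma_0$, as in Lemma \ref{lem:wreath}(3).

\begin{prop}\label{prop:V}
There is a compact framed rationally aspherical $81$-manifold $V$ with group $\Gamma_0$ and boundary $Z_{01}\sqcup Y$. Here $Y$ is connected, $\pi_1(Y)=\Gamma_0$, and $C(Y)$ is $\phi$-acyclic.
\end{prop}

\begin{proof}
Work over $\BQ\Gamma_0$. Lemmas \ref{lem:wreath}(3) and \ref{lem:L} give maps
\[
F\to P^+\to C(Z^+)\simeq\BQ[\Gamma_0/G].
\]
The first is a $\phi$-equivalence, and the composite has cone $\BQ$. Take the fibres of the maps from these three complexes to $C(Z^+,Z_{01})=\BQ\Gamma_0[1]$. We obtain
\begin{equation}\label{eq:J}
J\to P\to C(Z_{01}).
\end{equation}
Here $J$ is a finite free complex in degrees $0,\dots,50$, the first map is a $\phi$-equivalence, and the composite is the fibre of the augmentation $C(Z_{01})\to\BQ$.

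The intersection form is null-homotopic on $J$. By (G) there is a Poincar\'e pair $C(Z_{01})\oplus\cY\to\BQ$ in which the fibre of $\cY\to\BQ$ is $J^*[79]$. This lies in degrees $\ge29$. Since $3\cdot29>80$, Proposition \ref{prop:realize} provides $V$.

By Poincar\'e--Lefschetz duality, $C(V,Y)\simeq C(V,Z_{01})^*[81]\simeq J^*[80]$. The composite $C(Z_{01})\to C(V)\to C(V,Y)$ is the intersection pairing with $J$. Over either Novikov ring, $C(V)\to C(V,Y)$ therefore becomes the map $\overline H\to\Lambda^*[80]$ given by the form. This is an isomorphism, because $\Lambda$ is a Lagrangian. So $C(Y)$ is $\phi$-acyclic.
\end{proof}

\subsection{Closing up}
Let $W$ be obtained from $V$ by gluing $Z_0$ to $Z_1$. It is framed, and $\partial W=Y$. Its fundamental group $\Gamma$ is the HNN extension of $\Gamma_0$ in which a stable letter $t$ conjugates one copy of $\pi$ to the other. The universal cover of $W$ is a tree of $\BQ$-acyclic spaces, so $W$ is rationally aspherical. Comparing presentations gives $\Gamma=(\pi*\BZ)\langle L\rangle$. Hence $\Gamma$ is normally poly-free.

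Put $U=W\times\Sigma\times\Sigma$. For $q\ge1$ define $\phi_q\colon\pi_1(U)\to\BZ$ as follows. It equals $\phi$ on $\Gamma_0$, it sends $t$ to $q$, and on each of the two new surface groups it is a fixed epimorphism. Let $G_q=\ker\phi_q$.

\begin{prop}\label{prop:euler}
The complex $C(U)\simeq\BQ$ is $\phi_q$-acyclic, and $\chi_{G_q}(\BQ)=c_0-8q$ for an integer $c_0$ independent of $q$.
\end{prop}

\begin{proof}
Let $Q$ be a $\phi$-acyclic perfect complex over $\BQ\Gamma_0$. Its induction to $\pi_1(U)$ is $\phi_q$-acyclic. Since $\phi$ is onto, we have $\pi_1(U)=G_q\Gamma_0$. As a $G_q$-complex, this induction is therefore induced from $G_q\cap\Gamma_0=\ker\phi$. By (D) it is perfect over $\BQ G_q$, with Euler characteristic $\chi_{\ker\phi}(Q)$. This number does not depend on $q$.

By Mayer--Vietoris, $C(W)$ is the cone of $i_0-t\,i_1\colon C(Z)\to C(V)$, where $i_0,i_1$ are the two inclusions. By \eqref{eq:J} there is a $\phi$-equivalence $C(V)\to\cone(P\to C(Z_{01}))$ under $C(Z_{01})$. We also have a commutative diagram
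\[
\begin{CD}
C(Z) @<<< E @>>> H\\
@VVV @VVV @VVV\\
\cone(P\to C(Z_{01})) @<<< \cone(P\to E_0\oplus E_1) @>>> \overline H
\end{CD}
\]
whose vertical maps are $i_0-t\,i_1$ and whose horizontal maps are induced from $\phi$-equivalences over $\Gamma_0$. By the first paragraph, we may replace $C(W)$ by $\cone(H\to\overline H)$. This does not affect $\phi_q$-acyclicity, and it changes the Euler characteristic by a constant.

The module $\overline H$ is $\Theta\oplus\langle z'_0,z_1\rangle$. The map $H\to\overline H$ is given on bases by
\[
z\mapsto-t\,z_1,\qquad z'\mapsto z'_0,\qquad x\mapsto(1-t)x\quad\text{for $x$ in the basis of }\Theta .
\]
So its cone consists of one copy of $\BQ[\Gamma/\langle t\rangle]$ for each basis element of $\Theta$, in the same degree. It is $\phi_q$-acyclic, since $\phi_q(t)\ne0$.

Finally, $\BQ[\pi_1(U)/\langle t\rangle]$ is free of rank $q$ over $\BQ G_q$. After tensoring with $C(\Sigma\times\Sigma)$, our cone thus has Euler characteristic $q\cdot\chi_\pi(\Theta)\cdot\chi(\Sigma)^2=-8q$.
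\end{proof}

\section{Realizing the fibres}\label{sec:fibres}

In this section we adapt the handle trading argument of Browder and Levine \cite{BL} to rational coefficients.

Let $U$ now be any compact connected framed manifold of dimension $D\ge7$. Let $\phi\colon\pi_1(U)\to\BZ$ be onto, with finitely presented and normally poly-free kernel $G$, and assume that $C(U)$ is $\phi$-acyclic. Let $\overline U$ be the infinite cyclic cover. Homology and cohomology are taken with coefficients in $\BQ G$.

A \emph{cut} is a compact connected hypersurface $F$ that separates $\overline U$ into neighbourhoods $U_+$ and $U_-$ of its two ends, and for which $\pi_1(F)\to G$ is an isomorphism. By van Kampen's theorem, $\pi_1(U_\pm)=G$ as well. The cut is \emph{exact} if $H_*(\overline U,F)=0$.

\begin{prop}\label{prop:fibre}
\begin{enumerate}
\item If $D=2k$ and $U$ is closed, there is an exact cut.
\item Let $D=2k+1$, and let $U$ be rationally aspherical. Suppose that $\partial U$ is connected, that $\phi$ maps $\pi_1(\partial U)$ onto $\BZ$, and that $F_0$ is an exact cut for $\partial U$. Then $F_0$ bounds a compact framed rationally aspherical manifold with fundamental group $G$.
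\end{enumerate}
\end{prop}

\begin{proof}
Take a compact hypersurface separating the ends, with boundary $F_0$ in case (2). Since $G$ is finitely presented, the usual exchange of $1$- and $2$-handles in the interior turns it into a cut $F$ \cite{BL,Ca}. By (D), the complex
\[
C(\overline U,F)=C(U_+,F)\oplus C(U_-,F)
\]
is perfect over $\BQ G$. So are its two summands.

We claim that
\begin{equation}\label{eq:duality}
H^j(U_\pm,F)\cong H_{D+1-j}(U_\mp,F).
\end{equation}
Since the boundary cut is empty or exact, $H^j(U_+,F)=H^j(U_+,\partial U_+)$. By Poincar\'e duality this is the locally finite homology $H^{\mathrm{lf}}_{D-j}(U_+)$. One of the two Novikov complexes of $U$ is an extension of $C(U_-,F)$ by $C^{\mathrm{lf}}(U_+)$. It is acyclic, so the boundary map $H_{D+1-j}(U_-,F)\to H^{\mathrm{lf}}_{D-j}(U_+)$ is an isomorphism. The other sign is symmetric, and \eqref{eq:duality} follows. Note that the resulting pairing of two relative classes is, up to sign, the intersection number of their boundaries in $F$.

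Given an embedded $j$-disc in $(U_+,F)$ with $2\le j\le k$, we may transfer a neighbourhood of it to $U_-$. This \emph{trade} gives a new cut. It kills the class of the disc in $H_j(U_+,F)$ and leaves the lower degrees unchanged. It does not change $H_i(U_-,F)$ for $i<D-j$. If the disc is trivial, it adds a free summand to $H_{D-j}(U_-,F)$.

The lowest nonzero module $H_j(U_\pm,F)$ is finitely generated, and multiples of its generators are represented by discs. These can be taken embedded and disjoint. For $2j<D$ this is general position. For $2j=D$ one pipes the double points off the boundary, which is possible because $\pi_1(F)=\pi_1(U_\pm)$ \cite[Chapter 4]{Wa}.

\medskip
\noindent\emph{Case 1: $D=2k$.} Trade discs of dimension less than $k$ on both sides, and then $k$-discs in $U_+$. We reach
\[
H_j(U_+,F)=0\ \text{ for }j\le k,\qquad H_j(U_-,F)=0\ \text{ for }j<k .
\]
By \eqref{eq:duality}, the complex $C(U_-,F)$ has no cohomology above degree $k$. So it is a projective module in degree $k$. By (A) and trivial trades we may take this module free. Trading multiples of a basis makes $C(U_-,F)$ acyclic. By \eqref{eq:duality}, $C(U_+,F)$ is then acyclic too.

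\medskip
\noindent\emph{Case 2: $D=2k+1$.} Trade until $H_j(U_\pm,F)=0$ for $j\le k$. By \eqref{eq:duality}, the complexes $C(U_\pm,F)$ are then projective modules $P_\pm$ in degree $k+1$, dual to each other. As before we may take them free.

Since $\overline U$ is rationally aspherical, the reduced rational homology of $\widetilde F$ is $P_+\oplus P_-$, in degree $k$. The submodule $P_+$ is isotropic, because its elements bound in $U_+$. The intersection form pairs it perfectly with $P_-$.

By Lemma \ref{lem:embed} we can do framed surgery on multiples of a basis of $P_+$, in the interior of $F$. Let $X$ be the result and $\Omega$ the trace. The reduced rational homology of $\widetilde\Omega$ is $P_-$. The complex $C(\Omega,X)$ is $P_+^*$ in degree $k$, and the map $P_-\to P_+^*$ is the intersection pairing. This is an isomorphism, so $\widetilde X$ is $\BQ$-acyclic.
\end{proof}

\section{The proofs of Theorems \ref{thm:fillings} and \ref{thm:MW}}\label{sec:proofs}

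\noindent\textbf{Proof of Theorem \ref{thm:fillings}.}
Let $U=W\times\Sigma\times\Sigma$ be the $85$-manifold of Section \ref{sec:W}. Its boundary is $Y\times\Sigma\times\Sigma$. The restriction of $\phi_q$ to $\pi_1(\partial U)$ is onto and does not depend on $q$. Its kernel is finitely presented by (E), and so is $G_q$. Both groups are normally poly-free.

By Proposition \ref{prop:V}, the complex $C(\partial U)$ is acyclic over the Novikov rings of this restriction. Proposition \ref{prop:fibre}(1) gives an exact cut $F_0$ for $\partial U$, which we fix once and for all. By Propositions \ref{prop:euler} and \ref{prop:fibre}(2), for each $q\ge1$ the manifold $F_0$ bounds a framed rationally aspherical $84$-manifold $X_q$ with group $G_q$. Finally,
\[
\chi(X_q)=\chi_{G_q}(\BQ)=c_0-8q .
\]
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:MW}.}
Let $\Sigma_g$ be the closed oriented surface of genus $g$, and let $\Sigma_g^\circ$ be $\Sigma_g$ with an open disc removed. Fix an integer $j$. For large $g$ put $q=2^{m+38}g+j$, and form the boundary connected sum
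\[
A_g=(X_q\times\Sigma_2^{\,m-42})\ \natural\ (\Sigma_3^{\,m-1}\times\Sigma_g^\circ).
\]
This is a framed rationally aspherical $2m$-manifold with normally poly-free fundamental group. Its boundary does not depend on $g$ or $j$. Moreover
\begin{align*}
(-1)^m(\chi(A_g)+1)&=2^{m-42}(c_0-8q)+4^{m-1}(2g-1)\\
&=2^{m-42}(c_0-8j)-4^{m-1}
\end{align*}
does not depend on $g$.

Fix a smooth flag triangulation $T$ of the common boundary, with at least $3m$ vertices, and put $M_g=R(A_g,T)$. By Lemmas \ref{lem:wreath} and \ref{lem:davis}, this is a closed framed rationally aspherical manifold with normally poly-free fundamental group. By \eqref{eq:davis}, the number $e=\chi(M_g)$ is independent of $g$. It is divisible by $2^m$, since a simplex of $T$ has at most $2m$ vertices. It is a nonconstant affine function of $j$, so we can choose $j$ to make $e$ positive or negative. This proves (1).

Next we define a map of degree $\pm1$,
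\[
(u,v)\colon M_g\longrightarrow\Sigma_3^{\,m-1}\times\Sigma_g .
\]
Let $p\colon A_g\to\Sigma_3^{\,m-1}\times\Sigma_g^\circ$ collapse the first summand to a boundary point. The map $u$ is the projection $M_g\to A_g$ followed by the first component of $p$. On one chamber, $v$ is the second component of $p$ followed by $\Sigma_g^\circ\to\Sigma_g^\circ/\partial\Sigma_g^\circ=\Sigma_g$. This is constant on the boundary of the chamber, and we extend it by the same constant. A generic point has exactly one preimage.

By Milnor's theorem \cite{Mi}, $\Sigma_g$ carries a flat $\mathrm{SL}(2,\BR)$-bundle of Euler number $\ell$ whenever $|\ell|\le g-1$. For even $\ell$ it is stably trivial. Take Euler number $2$ on each factor $\Sigma_3$, and an even Euler number $\ell$ on $\Sigma_g$. The pullback of the product bundle to $M_g$ is flat and stably trivial, with Euler number $\pm2^{m-1}\ell$. This proves (2).
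\qed

\end{document}
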